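\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Laz}{\mathbb{L}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\mmu}[1]{\boldsymbol{\mu}_{#1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\Kh}{\widehat{K}}
\newcommand{\Mb}{M^{\bullet}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\End}{End}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{mainthm}[equation]{Main Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{lowlem}[equation]{Lowering Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}
\theoremstyle{remark}
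\newtheorem{rmk}[equation]{Remark}

\newenvironment{pf}{\noindent{\sl Proof:}}{\hfill$\qed$\medskip}
\newenvironment{para}[1]{\smallskip\noindent\refstepcounter{equation}{\bf\theequation. #1.}}{\par\smallskip}
\newenvironment{para*}{\smallskip\noindent\refstepcounter{equation}{\bf\theequation.}}{\par\smallskip}

\begin{document}

\title[Even complex cobordism]{Spin groups and extraspecial groups have even complex cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a spin group of any rank or an extraspecial $p$-group of any order. We show that the Morava $K$-theories and the complex cobordism of $BG$ are concentrated in even degrees, that Totaro's cycle map identifies the Chow ring of $BG$ with $MU^*(BG)\,\widehat\otimes_{MU^*}\Z$, and that this ring is finitely generated. This proves, for both families, the evenness conjectures of Kono--Yagita and Hopkins--Kuhn--Ravenel and a conjecture of Totaro.
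\end{abstract}

\maketitle

\tableofcontents

\bigskip

The classifying space of a complex linear algebraic group $G$ has both a Chow ring and a complex cobordism ring, and Totaro \cite{Tot99} connected them by a ring homomorphism
\[
\mathrm{cl}_G \colon CH^*(BG) \longrightarrow MU^*(BG)\,\widehat\otimes_{MU^*}\Z .
\]
(The target is the quotient of $MU^*(BG)$ by the closure of $MU^{<0}\cdot MU^*(BG)$ in the topology defined by the skeleta of $BG$.)

Two basic questions are whether $MU^*(BG)$ vanishes in odd degrees and whether $\mathrm{cl}_G$ is bijective. Kono and Yagita \cite{KY} conjectured evenness for compact Lie groups, and Hopkins, Kuhn, and Ravenel conjectured it for the Morava $K$-theories $K(s)$ of finite groups, see \cite{HKR}. Kriz \cite{Kriz} found a finite counterexample, so the problem is to decide which groups have this property. Totaro \cite{Tot99} conjectured that evenness forces $\mathrm{cl}_G$ to be bijective.

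The answers are known for the general linear, symplectic, and orthogonal groups. For two other classical families, the published results that we know of cover only small cases. For spin groups, there are calculations in low rank in \cite{KY}, and the Chow rings of $B\Spin_7$ and $B\Spin_8$ were found in \cite{Gui} and \cite{Mol}. (Work on general $n$, such as \cite{Baek}, concerns the image in the Chow ring of a maximal torus.) For extraspecial groups, one has the groups of order $p^3$ \cite{TY} and some further cases at the prime 2 \cite{SY01}, \cite{SY04}, \cite{Tot14}. We treat both families completely.

\begin{mainthm} \label{MT}
Suppose that $G$ is $\Spin_n$ for some $n \ge 3$, or an extraspecial $p$-group for some prime $p$. Then:
\begin{enumerate}
\item $K(s)^{\odd}(BG) = 0$ at every prime and for every $s \ge 1$;
\item $MU^*(BG)$ is torsion-free and concentrated in even degrees;
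\item $\mathrm{cl}_G$ is an isomorphism, and the ring $CH^*(BG)$ is finitely generated.
\end{enumerate}
\end{mainthm}

\begin{para*}
For an extraspecial $p$-group $G$, part (1) determines the size of $K(s)^*(BG)$ at the prime $p$. Indeed, its Euler characteristic is the number of conjugacy classes of commuting $s$-tuples in $G$ \cite[Thm.~B]{HKR}, and by (1) this number is its dimension over $K(s)^*$.
\end{para*}

\begin{para*}
Spin groups have been expected to behave badly from $n = 15$ on. Their classifying spaces are stably rational for $n \le 14$ \cite{RS}, whereas for larger $n$ Merkurjev conjectures that they are not retract rational \cite{Mer}, and Pirisi and Talpo predict an anomalous class in the Grothendieck ring of stacks \cite{PT}. We do not decide those conjectures. But cobordism shows no change of behavior at $n = 15$, and the motive of $B\Spin_n$ is mixed Tate for all $n$ (see \ref{tate}).
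\end{para*}

\medskip

All parts of the Main Theorem come from a single vanishing statement. Each of our groups has a distinguished central subgroup $\mmu{p}$: the kernel of $\Spin_n \to SO_n$ (where $p = 2$), or the center of the extraspecial group. Put
\[
\Gh := (G \times \Gm)/\mmu{p}.
\]
For a module $M$ over the algebraic cobordism spectrum $MGL$ and a motivic space $\cX$, write $\Mb(\cX) := \bigoplus_{b \in \Z} M^{2b,b}(\cX)$.

\begin{thm} \label{VT}
Let $G$ be as in the Main Theorem and let $M$ be an $MGL$-module. If $\Mb(BD) = 0$ for every diagonalizable group $D$, then $\Mb(B\Gh) = 0$.
\end{thm}

The starting point is the method of \emph{small representations} in \cite[\S3]{Gar}, credited there to Rost: if a group has an open orbit in $\pr(V)$, then its torsors come from the stabilizer. Section \ref{smallsec} gives a cohomological form of this principle and uses it to pass from spin groups to Heisenberg groups. That form is an instance of the stratification method of \cite{Vez} and \cite{MRV}, and the parallel reduction in the Grothendieck ring is in \cite{PT}.

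The basic representation of a Heisenberg group is far from small. Nevertheless, the stabilizers in its projective space supply one class, of large degree, that annihilates $\Mb$. In Section \ref{heissec} we show that the annihilator is stable under divided differences, and the calculation in Section \ref{divsec} then lowers that class to a unit. The operators come from the substitution $y \mapsto y(a + bx)$. This is the elementary move in Rost's chain lemma for symbols \cite{Rost}, and iterating it until a degree prime to $p$ appears is also his idea. Divided differences for modular reflection groups were studied by Kac and Peterson \cite{KP}, and for formal group laws by Bressler and Evens \cite{BE}. Section \ref{proofsec} deduces the two theorems.

\begin{rmk}[Generators]
The proof does not give presentations of these rings. In particular, we do not show that $K(s)^*(BG)$ is spanned by transfers of Euler classes, the stronger property called ``goodness'' in \cite{HKR}.
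\end{rmk}

\subsection*{Notations and conventions}
All varieties and algebraic groups are over $\C$, and $\pr(V)$ is the space of lines in $V$, with tautological bundle $\cO(-1)$. We write $\Laz = MU^*$ for the Lazard ring, $+_F$ for its formal group law, and $[n](t)$ for the $n$-series. Power series rings are graded, i.e., they are direct sums of their homogeneous parts.

We regard $MGL$ as a highly structured commutative ring in the stable motivic homotopy category. Shifts $M[i]$, cofibers, products, and function spectra of $MGL$-modules are then again $MGL$-modules. For a smooth variety $X$, the ring $MGL^\bullet(X)$ is the algebraic cobordism ring $\Omega^*(X)$ of \cite{LM}, and $MGL^{a,b}(X) = 0$ for $a > 2b$ \cite{Lev}, \cite{Hoy}. In particular, $MGL^\bullet(\operatorname{Spec}\C) = \Laz$.

An $MU$-module spectrum $h$ defines an $MGL$-module, via the right adjoint of complex realization. We denote it again by $h$; it satisfies $h^{a,b}(\cX) = h^a(\cX(\C))$.

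\section{Small representations} \label{smallsec}

In this section $G$ is any linear algebraic group and $M$ is any $MGL$-module.

\begin{para}{Borel constructions} \label{borel}
Fix a faithful representation $W$ of $G$, and let $E_j$ be the variety of injective linear maps $W \to \C^j$. For a smooth quasi-projective variety $X$ with a linearized action of $G$, let $X_G$ be the motivic space $\operatorname{colim}_j\, (X \times E_j)/G$. Up to equivalence, it depends only on the quotient stack $[X/G]$. When $X$ is a point it is $BG$, and $(G \times^H X)_G \simeq X_H$ for a subgroup $H$. See \cite[\S4.2]{MV} and \cite{Kri}.

The group $\Mb(X_G)$ is a graded module over $MGL^\bullet(X_G)$, where equivariant vector bundles have Chern classes. We use the following standard properties. They hold on the level of $MGL$-modules for smooth varieties (see e.g.~\cite{Deg}), and so pass to the colimit.
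\begin{itemize}
\item $M$-cohomology is invariant under torsors for vector bundles.
\item For an equivariant vector bundle $V$ of rank $r$ on $X$ and $\xi := c_1(\cO(-1))$, we have $\Mb(\pr(V)_G) = \bigoplus_{i<r} \xi^i\, \Mb(X_G)$. The class $c_r(V)$ vanishes if $V$ has an invariant section without zeros.
\item For a smooth closed $G$-stable $Y \subset X$ of codimension $c$, there is an exact Gysin sequence
\begin{multline*}
\qquad M^{a-2c,b-c}(Y_G) \to M^{a,b}(X_G) \to M^{a,b}((X \setminus Y)_G) \\
\to M^{a+1-2c,b-c}(Y_G).
\end{multline*}
\item An equivariant elementary Nisnevich square gives a Mayer--Vietoris sequence.
\end{itemize}
Also, $MGL^\bullet(B(\Gm^k \times GL_r)) = \Laz[[t_1, \ldots, t_k, c_1, \ldots, c_r]]$, where the $t_i$ and $c_j$ are the Chern classes of the standard representations.
\end{para}

The second part of the next lemma is our substitute for \cite[Lem.~3.1]{Gar}.

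\begin{lem} \label{smalllem}
{\rm (1)} If $Y \subset X$ is smooth, closed, and $G$-stable, and $\Mb(Y_G) = 0$, then $\Mb(X_G) \to \Mb((X \setminus Y)_G)$ is injective.

{\rm (2)} Let $V$ be a nonzero representation such that $G$ has finitely many orbits in $\pr(V)$. If $\Mb(BH) = 0$ for the stabilizer $H$ of each point of $\pr(V)$, then $\Mb(BG) = 0$.
\end{lem}

\begin{pf}
Part (1) is read off from the Gysin sequence. For (2), remove the orbits from $\pr(V)$ one at a time, always choosing one that is closed in what remains. By (1), $\Mb(\pr(V)_G) = 0$, and this group contains $\Mb(BG)$ as a summand.
\end{pf}

\begin{eg}[Spin groups] \label{spin.eg}
For $r + a + 2b = n$, put
\[
K(r,a,b) := SO_n \cap (O_r \times O_1^{a} \times SO_2^{b}),
\]
and let $\Kh(r,a,b)$ be its inverse image in $\widehat{\Spin}_n$. This is a central extension of $K(r,a,b)$ by $\Gm$, and $\Kh(n,0,0) = \widehat{\Spin}_n$.

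If $r \le 1$ or $(r,a) = (2,0)$, then $K(r,a,b)$ is a product of copies of $\mmu{2}$ and $\Gm$. In all other cases, Witt's theorem shows that it has two orbits in $\pr(\C^r)$, the quadric and its complement. The stabilizer of a non-isotropic line is $K(r-1,a+1,b)$, as in \cite[Ex.~3.2]{Gar}. The stabilizer of an isotropic line is the semidirect product of a vector group with $K(r-2,a,b+1)$. By homotopy invariance, its inverse image in $\widehat{\Spin}_n$ has the same cohomology as $\Kh(r-2,a,b+1)$.

Lemma \ref{smalllem}(2) and induction on $r$ now give the following: \emph{if $\Mb(B\Gamma) = 0$ for every central extension $\Gamma$ of a group $\mmu{2}^k \times \Gm^b$ by $\Gm$, then $\Mb(B\widehat{\Spin}_n) = 0$.}
\end{eg}

\section{Divided differences} \label{divsec}

Fix a prime $p$ and an integer $m \ge 1$, and put $q := p^m$. Give $\Z^{2m}$, with basis $e_1, \ldots, e_{2m}$, the standard symplectic form $\ip{\ ,\ }$, and let $A := \Z^{2m}/p\Z^{2m}$.

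\begin{para*} \label{divdef}
Let $S = \Fp[t_1, \ldots, t_{2m}]$ be the symmetric algebra of $A$, where $t_i$ corresponds to $e_i$. More generally, write $t_w$ for the linear form corresponding to $w \in A$. For nonzero $v \in A$, the transvection $s_v$ and the \emph{divided difference} $\Delta_v$ are given by
\[
s_v(t_w) = t_w + \ip{v,w}\, t_v \qquad \text{and} \qquad \Delta_v f = (s_v f - f)/t_v .
\]
The $s_v$ generate the symplectic group $Sp(A)$.

We view $S$ as the ring of polynomials on the dual symplectic space $A^*$. Call $f \in S$ \emph{visible} if its restriction to some Lagrangian subspace of $A^*$ is a nonzero polynomial. The invisible polynomials form an $Sp(A)$-stable ideal.
\end{para*}

\begin{para}{Dickson invariants} \label{dickson}
For an $m$-dimensional $\Fp$-vector space $L$, define polynomials $d_j$ on $L$ by
\[
\prod_{\chi \in L^*} (T + \chi) = \sum_{j=0}^m d_j\, T^{p^j}.
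\]
By Dickson's theorem \cite{Wil}, the $GL(L)$-invariant polynomials form a polynomial ring on $d_0, \ldots, d_{m-1}$, and $d_j$ has degree $q - p^j$. These degrees are distinct and at least $q/2$. So a homogeneous invariant whose degree lies strictly between $0$ and $q$ is a scalar multiple of a single $d_j$.
\end{para}

\begin{lem} \label{coeff}
Let $y_1, \ldots, y_{m-1}, x$ be linear coordinates on $L$. For $0 \le j < m$, the coefficient of $x^{p-1}$ in $d_j$ is a nonzero polynomial in the $y_i$.
\end{lem}

\begin{pf}
Write $d'_j$ for the corresponding polynomials in $m-1$ variables, with $d'_{-1} := 0$, and put $\eta_i := y_i^p - x^{p-1} y_i$. Since $\prod_{a \in \Fp} (T + ax) = T^p - x^{p-1}T$ is additive in $T$, we have
\[
\sum_{j} d_j\, T^{p^j} = \sum_{j} d'_j(\eta)\, (T^p - x^{p-1} T)^{p^j},
\]
so that
\[
d_j = d'_{j-1}(\eta) - x^{(p-1)p^j} d'_j(\eta).
\]
For $j = 0$, the coefficient of $x^{p-1}$ is $-d'_0(y_1^p, \ldots, y_{m-1}^p)$, which is not zero. For $j > 0$, it is
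\[
- \sum_i y_i \, \frac{\partial d'_{j-1}}{\partial y_i}(y_1^p, \ldots, y_{m-1}^p).
\]
Different summands have no monomials in common, so this vanishes only if $d'_{j-1}$ is a $p$th power. A $p$th root of an invariant is an invariant, and $d'_{j-1}$ is one of the polynomial generators of the ring of invariants. Hence it is not a $p$th power.
\end{pf}

\begin{prop} \label{divprop}
There are nonzero $v_1, \ldots, v_{q-1} \in A$ such that the constant $\Delta_{v_1} \cdots \Delta_{v_{q-1}} (t_1^{q-1})$ is not zero.
\end{prop}

\begin{pf}
The polynomial $t_1^{q-1}$ is visible. So it suffices to show that if $f$ is visible and homogeneous with $0 < \deg f < q$, then some $\Delta_v f$ is visible.

Suppose not. Then $s_v f - f$ is invisible for all $v$, and hence $gf - f$ is invisible for all $g \in Sp(A)$. This group is transitive on Lagrangians, and the stabilizer of a Lagrangian $L$ maps onto $GL(L)$. Therefore $f|_L$ is a nonzero $GL(L)$-invariant for every $L$. By \ref{dickson}, it is a nonzero multiple of some $d_j$ with $j < m$.

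Choose a hyperbolic plane $\Pi \subset A^*$ and a Lagrangian $L'$ of $\Pi^\perp$. Let $y$ be a variable point of $L'$, and for $w \in \Pi$ let $\gamma(w)$ be the coefficient of $x^{p-1}$ in $f(y + xw)$. This is a form of degree $p-1$ in $w$, whose coefficients are polynomials in $y$. Since $\Pi \cong \Fp^2$ and $p - 1 < 2(p-1)$, we have
\[
\sum_{w \in \Pi} \gamma(w) = 0 .
\]
Now $\gamma(0) = 0$. For $w \ne 0$, the subspace $L' \oplus \Fp w$ is Lagrangian, so $\gamma(w) \ne 0$ by Lemma \ref{coeff}. Moreover, $SL(\Pi) \subset Sp(A)$ fixes $L'$ pointwise and is transitive on the nonzero $w$, so all these $\gamma(w)$ are equal. The sum is thus $p^2 - 1$ times a nonzero polynomial, a contradiction.
\end{pf}

\section{Heisenberg groups} \label{heissec}

\begin{para}{Definition of $P_m$} \label{Pdef}
Fix a primitive $p$th root of unity $\zeta$. The \emph{Heisenberg group} $P_m$ is generated by a central $\Gm$ and elements $x_1, \ldots, x_{2m}$ with
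\[
x_i^p = 1 \qquad \text{and} \qquad x_i x_j = \zeta^{\ip{e_i, e_j}} x_j x_i .
\]
Thus $P_0 = \Gm$ and $P_m/\Gm = A$. By the Stone--von Neumann theorem, $P_m$ has a unique irreducible representation $V$ on which $\Gm$ acts with weight one. It is faithful of dimension $q$, and we use it to view $P_m$ as a subgroup of $GL(V)$.

For $w \in A$, let $L_w \subset \End(V)$ be the line spanned by the preimages of $w$. Conjugation makes $L_w$ a one-dimensional representation of $P_m$, and $L_{w+w'} \cong L_w \otimes L_{w'}$. If $v \ne 0$, then $L_v$ contains an element $x$ of order $p$. Its centralizer $H_v$ in $P_m$ has index $p$ and is isomorphic to $P_{m-1} \times \mmu{p}$. The group $P_m$ permutes the $p$ eigenspaces of $x$ transitively, with stabilizer $H_v$.
\end{para}

\begin{lem} \label{extlem}
Every central extension of $\mmu{p}^k \times \Gm^b$ by $\Gm$ is isomorphic to $P_m \times D$ for some $m \ge 0$ and some diagonalizable group $D$.
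\end{lem}

\begin{pf}
The commutator defines an alternating pairing on $\mmu{p}^k \times \Gm^b$, whose radical $D$ contains $\Gm^b$. Choose a complement to $D$ inside $\mmu{p}^k$. Lifting a symplectic basis of the complement to elements of order $p$ identifies its inverse image with some $P_m$. The inverse image of $D$ is central and diagonalizable, so it is isomorphic to $\Gm \times D$.
\end{pf}

The rest of the section proves the following.

\begin{prop} \label{heisprop}
Let $m \ge 1$ and let $M$ be an $MGL$-module. If $\Mb(B(P_{m-1} \times \mmu{p})) = 0$, then $\Mb(BP_m) = 0$.
\end{prop}

\begin{para}{The annihilator}
We abbreviate $P := P_m$ and $N := \Mb(BP)$, and we assume that $\Mb(BH_v) = 0$ for all nonzero $v \in A$. The graded ring
\[
\cR := \Laz[[t_1, \ldots, t_{2m}, c_1, \ldots, c_q]]
\]
acts on $N$, with $t_i$ acting as $c_1(L_{e_i})$ and $c_j$ as $c_j(V)$. Let $J \subset \cR$ be the annihilator of $N$. We will show that $J = \cR$.

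Write $f \mapsto \bar{f}$ for the homomorphism $\cR \to S$ that kills $p$, $\Laz^{<0}$, and all the $c_j$.
\end{para}

\begin{lem} \label{firstlem}
The ideal $J$ contains a homogeneous element $f$ of degree $q - 1$ with $\bar{f} = t_1^{q-1}$.
\end{lem}

\begin{pf}
Put $L := L_{e_1}$ and $v := -e_1$. A nonzero element $x \in L_v$ defines a $P$-equivariant map $V \to V \otimes L$, and hence an invariant section of the bundle
\[
B := \operatorname{Hom}\bigl(\cO(-1), V/\cO(-1)\bigr) \otimes L
\]
of rank $q-1$ on $\pr(V)$. This section vanishes exactly on the set $Y$ of eigenlines of $x$. We have $Y = P \times^{H_v} \pr(V_0)$ for one eigenspace $V_0$, so $\Mb(Y_P) = 0$ by the projective bundle formula. The class $c_{q-1}(B)$ vanishes on the complement of $Y$. By Lemma \ref{smalllem}(1), it annihilates $\Mb(\pr(V)_P)$.

The bundle $B$ is equivariant for the larger group $GL(L) \times GL(V)$. Computing with that group, we can write
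\[
c_{q-1}(B) = \sum_{i<q} f_i\, \xi^i \qquad \text{with $f_i \in \Laz[[t_1, c_1, \ldots, c_q]]$.}
\]
By the projective bundle formula again, every $f_i$ annihilates $N$. Restricting to the subgroup $GL(L)$ and to a point of $\pr(V)$ sets the $c_j$ and $\xi$ equal to zero and turns $B$ into $L^{\oplus (q-1)}$. Hence $f_0(t_1, 0, \ldots, 0) = t_1^{q-1}$, and we take $f := f_0$.
\end{pf}

\begin{para}{A family of Heisenberg subgroups} \label{family}
Fix a nonzero $v \in A$ and choose $u \in A$ with $\ip{v,u} = 1$. Pick $x \in L_v$ and $y \in L_u$ of order $p$, and write $H := H_v$. The group $P$ acts by conjugation on the projective line
\[
\pr^1 := \pr(\C \oplus L_v) = \{ [a + bx] \} \subset \pr(\End(V)).
\]
The non-invertible elements form a set $Z$ of $p$ points, which is a single orbit $P/H$. Put $U := \pr^1 \setminus Z$. It contains the fixed point $\infty := [x]$.

For $[z] \in U$, define a homomorphism $\rho_z \colon A \to PGL(V)$ by
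\[
\rho_z(w) = L_w \ \text{ for $w \in v^\perp$} \qquad \text{and} \qquad \rho_z(u) = [yz].
\]
This makes sense. Indeed, for $z = a + bx$, the element $(yz)^p = \prod_i (a + \zeta^i b x)$ is a nonzero scalar. Also, $z$ commutes with $L_w$ for $w \in v^\perp$, so $yz$ has the same commutators with these lines as $y$ does.

By the Stone--von Neumann theorem, $\rho_z$ is conjugate to the standard map $w \mapsto L_w$. The stabilizer of the standard map in $GL(V)$ is $P$, by Schur's lemma. Therefore
\[
T := \{ ([z], g) \in U \times GL(V) \mid \text{$g L_w g^{-1} = \rho_z(w)$ for all $w \in A$} \}
\]
is a $P$-torsor over $U$, for right multiplication on $g$. It carries a commuting left action of $P$, given by $h \cdot ([z], g) = ([hzh^{-1}], hg)$. This equivariant torsor defines a map
\[
\phi \colon U_P \simeq T_{P \times P} \longrightarrow BP,
\]
where the arrow is the projection to the second factor.
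\end{para}

\begin{lem} \label{philem}
The map $\phi$ has the following properties.
\begin{enumerate}
\item $\phi^* V \cong V$, and $\phi^* L_w \cong L_w \otimes \cO(-1)^{\otimes k}$ for every $w \in A$ and every integer $k \equiv \ip{v,w} \bmod p$.
\item The restriction of $\phi$ to $\{\infty\}_P = BP$ is an equivalence.
\item The composition $U_H \to U_P \xrightarrow{\phi} BP$ factors through $BH$.
\end{enumerate}
\end{lem}

\begin{pf}
(1) Multiplication by $g$ identifies $\phi^* V$ with $V$. Conjugation by $g$ identifies the fiber of $\phi^* L_w$ at $[z]$ with the line $\rho_z(w) \subset \End(V)$. Both identifications respect the left action of $P$. Thus $\phi^* L_w \cong L_w$ for $w \in v^\perp$, and $\phi^* L_u \cong L_u \otimes \cO(-1)$. The general case follows because $w - ku \in v^\perp$.

(2) The homomorphism $\rho_x$ has the same image as the standard one. So the fiber of $T$ over $\infty$ is a coset $gP$ with $g$ normalizing $P$, and the restriction of $\phi$ is induced by an automorphism of $P$.

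(3) At each point of $T$, we have $gxg^{-1} = \zeta^i x$ for some $i$. The points with $gxg^{-1} = x$ form an $H$-torsor over $U$ that is stable under the left action of $H$.
\end{pf}

\begin{para}{The operators $\partial_v$}
Now let $v = \sum v_i e_i$ be a vector in $\Z^{2m}$ with nonzero image in $A$. Put $n_i := \ip{v, e_i} \in \Z$ and
\[
\ell_v := [v_1](t_1) +_F \cdots +_F [v_{2m}](t_{2m}) \in \cR,
\]
so that $\ell_v$ acts on $N$ as $c_1(L_v)$. For homogeneous $f \in \cR$, define $f^\sharp$ and $f^\flat$ in $\cR[[\xi]]$ by
\[
f^\sharp := f\bigl(t_1 +_F [n_1](\xi), \ldots, t_{2m} +_F [n_{2m}](\xi), c_1, \ldots, c_q\bigr) = f + \xi f^\flat .
\]
Finally, set $\partial_v f := f^\flat|_{\xi = \ell_v}$. This operator lowers degrees by one. Since the formal group law is additive modulo $\Laz^{<0}$, we have
\begin{equation} \label{compat}
\overline{\partial_v f} = \Delta_v \bar{f}.
\end{equation}
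\end{para}

\begin{lowlem} \label{lowlem}
If $f \in J$ is homogeneous, then $\partial_v f \in J$.
\end{lowlem}

\begin{pf}
We use the notation of \ref{family}, and let $\xi$ act on $\Mb(\pr^1_P)$ as $c_1(\cO(-1))$. Fix $\alpha \in N$.

We first extend $\phi^* \alpha$ across $Z$. Pick $z_0 \in Z$ and put $U' := U \cup \{z_0\}$. The map $P \times^H U' \to \pr^1$ is \'etale and is an isomorphism over $Z$. It therefore gives a Nisnevich square, and an exact sequence
\[
\Mb(\pr^1_P) \longrightarrow \Mb(U_P) \oplus \Mb(U'_H) \longrightarrow \Mb(U_H).
\]
Since $\Mb(BH) = 0$, Lemma \ref{philem}(3) shows that $\phi^* \alpha$ vanishes on $U_H$. So the pair $(\phi^* \alpha, 0)$ comes from some $\beta \in \Mb(\pr^1_P)$.

By Lemma \ref{philem}(1), the restriction of $f^\sharp \beta$ to $U_P$ is $\phi^*(f \alpha) = 0$. As $Z_P \simeq BH$, Lemma \ref{smalllem}(1) gives $f^\sharp \beta = 0$. On the other hand, $\Mb(\pr^1_P) = N \oplus \xi N$ as an $\cR$-module, so $f \beta = 0$. Subtracting, we find
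\[
\xi f^\flat \beta = 0 .
\]

Write $f^\flat \beta = \gamma_0 + \xi \gamma_1$ with $\gamma_0, \gamma_1 \in N$. On $\pr(\C \oplus L_v)$ we have the relation $\xi^2 = \ell_v \xi$, so the last display says that $\gamma_0 + \ell_v \gamma_1 = 0$. But $\xi$ restricts to $\ell_v$ at $\infty$, so $\gamma_0 + \ell_v \gamma_1$ is the restriction of $f^\flat \beta$ to that point. That is,
\[
(\partial_v f) \cdot (\phi^* \alpha)|_\infty = 0 .
\]
By Lemma \ref{philem}(2), every element of $N$ is of the form $(\phi^* \alpha)|_\infty$.
\end{pf}

\begin{para}{Proof of Proposition \ref{heisprop}}
Take $f$ as in Lemma \ref{firstlem}, and lift the vectors from Proposition \ref{divprop} to $\Z^{2m}$. By the Lowering Lemma, $\partial_{v_1} \cdots \partial_{v_{q-1}} f$ is an element of $J$ of degree zero. By \eqref{compat}, its constant term is an integer prime to $p$.

The series $[p](t_1)$ also lies in $J$, because $L_{e_1}^{\otimes p}$ is trivial. Choose $v$ with $\ip{v, e_1} = 1$. Then $\partial_v([p](t_1))$ is an element of $J$ of degree zero with constant term $p$.

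An integral combination of these two elements has constant term $1$, so it is a unit of $\cR$. Hence $N = 0$. \hfill$\qed$
\end{para}

\begin{eg}[Integral cohomology]
Take $m = 1$, and let $M$ be singular integral cohomology shifted by one. The integral cohomology of $B(\Gm \times \mmu{p})$ vanishes in odd degrees, so Proposition \ref{heisprop} gives $H^{\odd}(BP_1, \Z) = 0$. This agrees with Leary's calculation of that ring \cite{Lea}.
\end{eg}

\section{Spin groups and extraspecial groups} \label{proofsec}

It remains to assemble the proofs of the two theorems. From now on, $G$ is as in the Main Theorem.

\begin{para}{Proof of Theorem \ref{VT}}
We claim that $\Mb(B(P_m \times D)) = 0$ for all $m$ and all diagonalizable $D$. For $m = 0$ this is the hypothesis. For $m \ge 1$, apply Proposition \ref{heisprop} to the function spectrum from $BD_+$ to $M$. The hypothesis of the proposition is then the claim for $m - 1$ and $\mmu{p} \times D$, which holds by induction.

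By Lemma \ref{extlem}, $\Mb(B\Gamma) = 0$ for every central extension $\Gamma$ of $\mmu{p}^k \times \Gm^b$ by $\Gm$. If $G$ is extraspecial, then $\Gh$ is such an extension. If $G = \Spin_n$, we conclude by Example \ref{spin.eg}. \hfill$\qed$
\end{para}

\begin{para}{From $\Gh$ to $G$} \label{gysin}
The group $G$ is the kernel of the surjective character $\psi \colon \Gh \to \Gm$ given by $(g, \lambda) \mapsto \lambda^p$. Thus $BG$ is the complement of the zero section in a line bundle over $B\Gh$. With $e := c_1(\psi)$, we obtain for every $M$ an exact sequence
\begin{equation} \label{gysinseq}
M^{a-2,b-1}(B\Gh) \xrightarrow{\ e\ } M^{a,b}(B\Gh) \to M^{a,b}(BG) \to M^{a-1,b-1}(B\Gh),
\end{equation}
which continues with multiplication by $e$. The same holds for the kernel of any surjective character of any group.

For diagonalizable $D$, both $MU^*(BD)$ and $K(s)^*(BD)$ are concentrated in even degrees \cite{Lan70}, \cite{HKR}. Applying Theorem \ref{VT} to $MU[1]$ and $K(s)[1]$ gives
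\begin{equation} \label{hateven}
MU^{\odd}(B\Gh) = 0 \qquad \text{and} \qquad K(s)^{\odd}(B\Gh) = 0 .
\end{equation}
\end{para}

\begin{para}{Morava $K$-theory}
By \eqref{gysinseq} and \eqref{hateven}, part (1) of the Main Theorem follows if multiplication by $e$ is injective on $Q := K(s)^*(B\Gh)$. We use Duflot's argument \cite{Duf}, in the form given by Broto and Henn \cite{BH}.

The multiplication map $\mu \colon \Gh \times \Gm \to \Gh$ induces a ring homomorphism $\mu^* \colon Q \to Q[[t]]$. It is injective, as one sees by setting $t = 0$, and $\mu^* e = e +_F [p](t)$. So it is enough to show that multiplication by $e +_F [p](t)$ is injective on $Q[[t]]$.

The skeletal filtration on $Q$ is Hausdorff, because the groups $K(s)^i$ of a finite complex are finite. Multiplication by $e$ raises this filtration. If we filter $Q[[t]]$ coefficientwise, then $e +_F [p](t)$ acts on each graded piece as $[p](t)$. This is a nonzero power series over the graded field $K(s)^*$, so it acts injectively. This proves (1).
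\end{para}

\begin{para}{Complex cobordism} \label{mu}
We use two published results. First, for a compact Lie group, and so for $G$, the ring $MU^*(BG)$ is the inverse limit of the cobordism rings of the finite skeleta \cite{Lan72}. Second, if a space of finite type has even Morava $K$-theories at a prime $l$, then its cohomology with coefficients in the $l$-completed Brown--Peterson spectrum is even and has no $l$-torsion \cite[Thms.~1.8, 1.9]{RWY}.

The $l$-completion of $MU$ is a product of even suspensions of that spectrum. So by (1), the group $(MU^\wedge_l)^*(BG)$ is even and torsion-free for every $l$. The cobordism groups of a finite complex are finitely generated, so the first result shows that $MU^*(BG)$ embeds in $\prod_l (MU^\wedge_l)^*(BG)$. This proves (2).
\end{para}

\begin{para}{Finite generation} \label{fg}
Let $I$ be a set, and let $M$ be the cofiber of the natural map $H(\Z^I) \to \prod_I H\Z$ of motivic Eilenberg--MacLane spectra. For a linear algebraic group $\Gamma$, the motivic cohomology of $B\Gamma$ in a given weight is that of $E_j/\Gamma$ for large $j$. It vanishes in bidegree $(2b+1, b)$, so
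\[
M^{2b,b}(B\Gamma) = \operatorname{coker}\bigl( CH^b(B\Gamma) \otimes \Z^I \to CH^b(B\Gamma)^I \bigr).
\]
This is zero for diagonalizable $\Gamma$, whose Chow groups are finitely generated. By Theorem \ref{VT}, it is zero for $\Gamma = \Gh$.

Take $I = CH^b(B\Gh)$. The tautological $I$-tuple then lies in the image, so all its entries lie in one finitely generated subgroup. Thus $CH^b(B\Gh)$ is finitely generated, and so is its quotient $CH^b(BG)$.

For an embedding $G \subset GL_r$, the ring $CH^*(BG)$ is generated as a module over $\Z[c_1, \ldots, c_r]$ by elements of degree at most $\dim (GL_r/G)$ \cite[\S14]{Tot99}. It is therefore a finitely generated ring.
\end{para}

\begin{para}{Algebraic cobordism} \label{alg}
Consider the following condition on a linear algebraic group $\Gamma$:
\begin{itemize}
\item[$(*)$] $MGL^{a,b}(B\Gamma) = 0$ for $a > 2b$, and $MGL^{2b,b}(B\Gamma) \to MU^{2b}(B\Gamma)$ is bijective for all $b$.
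\end{itemize}
Tori satisfy $(*)$. If $\Gamma$ satisfies $(*)$ and $MU^{\odd}(B\Gamma) = 0$, then the kernel of a surjective character of $\Gamma$ also satisfies $(*)$. Indeed, by \eqref{gysinseq} the required vanishing persists, and both sides of the comparison map are replaced by their quotients by $e$. In particular, all diagonalizable groups satisfy $(*)$.

Let $C$ be the cofiber of the map of $MGL$-modules $MGL \to MU$, so that we have exact sequences
\[
MGL^{a,b} \to MU^a \to C^{a,b} \to MGL^{a+1,b} \to MU^{a+1}.
\]
For diagonalizable $D$, condition $(*)$ and the evenness of $MU^*(BD)$ give $C^{2b,b}(BD) = C^{2b-1,b}(BD) = 0$. Apply Theorem \ref{VT} to $C$, to $C[-1]$, and to $MGL[i]$ for all $i \ge 1$. We conclude that $\Gh$ satisfies $(*)$. By \eqref{hateven}, so does $G$.
\end{para}

\begin{para}{The cycle map}
Put $X_j := E_j/G$ as in \ref{borel}, and give $\Omega^b(BG) := \varprojlim \Omega^b(X_j)$ the inverse limit topology. In the composition
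\[
MGL^{2b,b}(BG) \longrightarrow \Omega^b(BG) \longrightarrow \varprojlim MU^{2b}(X_j(\C)) = MU^{2b}(BG),
\]
the first map is surjective by the Milnor sequence, and the composite is bijective by \ref{alg}. So the second map is a continuous bijection.

We check that it is a homeomorphism. The group $CH^*(X_j)$ is a quotient of $CH^*(BG)$ and vanishes in large degrees, so it is finitely generated by \ref{fg}. Levine and Morel \cite{LM} proved that $\Omega^*(X_j) \otimes_{\Laz} \Z = CH^*(X_j)$. Since $\Omega^*(X_j)$ vanishes in degrees above $\dim X_j$, it is a finitely generated $\Laz$-module, hence countable. So $\Omega^b(BG)$ and $MU^{2b}(BG)$ are both limits of towers of countable discrete groups, and the open mapping theorem for Polish groups applies.

The maps $\Omega^*(X_{j+1}) \to \Omega^*(X_j)$ are surjective, because $X_{j+1}$ contains a vector bundle over $X_j$ as an open subset. Also $CH^b(BG) = CH^b(X_j)$ for large $j$. It follows that $CH^*(BG)$ is the quotient of $\Omega^*(BG)$ by the closure of $\Laz^{<0} \cdot \Omega^*(BG)$. As $MU^{\odd}(BG) = 0$, the homeomorphism above induces an isomorphism
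\[
CH^*(BG) \xrightarrow{\ \sim\ } MU^*(BG)\,\widehat\otimes_{MU^*}\Z .
\]
This map is $\mathrm{cl}_G$, since for smooth varieties Totaro's cycle map is the one induced by $\Omega^* \to MU^{2*}$ \cite{LM}. Together with \ref{fg}, this proves (3) and completes the proof of the Main Theorem. \hfill$\qed$
\end{para}

\begin{rmk}[Motives] \label{tate}
The motive of $BG$ lies in the localizing subcategory of Voevodsky's category generated by the Tate motives. To see this, let $M$ be a motive that receives no nonzero map from any $\Z(b)[a]$. Regard it as an $MGL$-module. It has no cohomology on $BD$ for $D$ diagonalizable, hence none on $B\Gh$ by Theorem \ref{VT} applied to its shifts, hence none on $BG$ by \eqref{gysinseq}. The Tate motives are compact, so the subcategory they generate is the left orthogonal of the class of all such $M$.
\end{rmk}

\providecommand{\bysame}{\leavevmode\hbox to3em{\hrulefill}\thinspace}
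\end{document}
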